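\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\sigl}{\sigma^{(2)}}
\newcommand{\wh}[1]{{\widehat{#1}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ab}{ab}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Aspherical fillings]{Aspherical fillings with Euler characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Edmonds asked whether every closed oriented aspherical 3-manifold is the $\pi_1$-injective boundary of a compact oriented aspherical 4-manifold with Euler characteristic zero. We show that the answer is no. The Hantzsche-Wendt manifold, the Heisenberg nilmanifold and infinitely many hyperbolic manifolds are counterexamples. The obstruction lies in $\R/\Z$, and the proof combines duality over the group von Neumann algebra with the recent solution of the Singer Conjecture in dimension four. For 3-manifolds with elementary amenable fundamental group there is no other obstruction, and we list those which bound in this way. It follows that every pair of integers with $\chi\geq3|\sigma|$ and $\chi\equiv\sigma \pmod 2$ is realized by a closed aspherical 4-manifold, and that a proposed construction of such manifolds with $\chi=\sigma>0$ cannot work.
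\end{abstract}

\maketitle

This paper determines which aspherical 3-manifolds with elementary amenable fundamental group are $\pi_1$-injective boundaries of aspherical 4-manifolds with Euler characteristic zero. Let $N$ be a closed oriented 3-manifold whose components are aspherical. A \emph{filling} of $N$ is a compact connected oriented aspherical topological 4-manifold $W$ with $\partial W=N$, such that the fundamental group of each component of $N$ injects into $\pi_1W$. Fillings always exist, by relative hyperbolization \cite{DJW}. They are natural pieces from which to assemble closed aspherical 4-manifolds, and Euler characteristics add when they are glued, so one wants fillings with $\chi$ as small as possible.

Edmonds \cite{Ed} asked whether every $N$ has a filling with $\chi=0$ (see also \cite[Question 1]{Ca}). The known results point towards a positive answer. Such fillings exist for torus bundles whose monodromy is a product of commutators in $\SL(2,\Z)$, and Capovilla \cite{Ca} showed that every $N$ with amenable fundamental group has a finite cover which admits one.

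Our results resemble those of Davis and Hillman \cite{DH}. They apply Poincar\'e-Lefschetz duality with coefficients in $\Z\pi$ to a compact aspherical 4-manifold with group $\pi$, obtain conditions on the boundary, and prove that these conditions are sufficient when $\pi$ is elementary amenable. Here $\pi$ is arbitrary, the amenability hypothesis is on the boundary, and the coefficients are in the von Neumann algebra of $\pi$. The resulting condition is expressed by the invariant
\[
\theta(N)=\tfrac12\bigl(\rho(N)+\kappa(N)\bigr)\in\R/\Z,
\]
where $\rho$ is the Cheeger-Gromov invariant of the universal cover (see \S\ref{s:notation}) and $\kappa(N)=b_0(N)+b_1(N)$ is the rational semicharacteristic.

\begin{maintheorem}\label{A}
If $W$ is a filling of $N$ then
\[
\chi(W)\geq|\sigma(W)-\rho(N)|
\quad\text{and}\quad
\chi(W)+\sigma(W)\equiv\kappa(N)\pmod2 .
\]
Hence if $\theta(N)\neq0$ every filling of $N$ has $\chi\geq1$.
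\end{maintheorem}

Thus the answer to Edmonds' question is no. The flat Hantzsche-Wendt manifold has an orientation reversing isometry, so $\rho=0$, and it is a rational homology sphere, so $\kappa=1$. Therefore $\theta=\frac12$. Injectivity on $\pi_1$ is essential: a circle bundle over the torus always bounds an aspherical disc bundle with $\chi=0$, but we shall see that it has a filling with $\chi=0$ only if its Euler number is divisible by 6.

The inequality in Theorem \ref{A} depends on the Singer Conjecture in dimension four, whose proof is at present available as a preprint \cite{OA}. Without that result our argument shows that a filling of $N$ with $\chi\leq0$, when $\theta(N)\neq0$, would yield a counterexample to the conjecture. None of the constructions below depends on \cite{OA}.

The converse holds in the elementary amenable case. Let $\ab\colon\SL(2,\Z)\to\Z/12$ be the abelianization, normalized so that $B=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ has image 1, and let $s(q,p)$ be the Dedekind sum.

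\begin{maintheorem}\label{B}
Let $N$ be connected, with elementary amenable fundamental group. Then $N$ has a filling with $\chi=0$ if and only if $\theta(N)=0$, and the filling may be chosen to be smooth. Explicitly, either
\begin{enumerate}
\item $N$ is a torus bundle or semi-bundle with gluing matrix $\varphi\in\SL(2,\Z)$, and the condition is that $\ab(\varphi)=0$ or $6$; or
\item $N$ is Seifert fibred over $S^2(3,3,3)$, $S^2(2,4,4)$ or $S^2(2,3,6)$, with Euler number $e$ and local invariants $(p_i,q_i)$, and the condition is that $e-12\sum s(q_i,p_i)\in6\Z$.
\end{enumerate}
\end{maintheorem}

For example, only two of the six orientable flat 3-manifolds have such fillings. When there is none we can often say what the least Euler characteristic is. The next theorem covers all torus bundles and semi-bundles.

\begin{maintheorem}\label{C}
Let $N$ be as in Theorem \ref{B}, and suppose that $6\theta(N)=0$. The least Euler characteristic of a filling of $N$ is
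\begin{enumerate}
\setcounter{enumi}{-1}
\item $0$, if $\theta(N)=0$;
\item $1$, if $\theta(N)=\frac12$ or $\pm\frac13$;
\item $1$ or $2$, if $\theta(N)=\pm\frac16$. If it is $1$ then there is a closed oriented aspherical $4$-manifold with $\chi=6$ and $\sigma=4$.
\end{enumerate}
\end{maintheorem}

We do not know which value occurs in the last case. Edmonds conjectured that $\chi\geq3|\sigma|$ for all closed oriented aspherical 4-manifolds \cite[Conjecture 4]{Ed}, and this would force the value 2. Our final result says that his inequality, if true, is the only constraint apart from parity.

\begin{maintheorem}\label{D}
Let $c$ and $d$ be integers with $c\geq3|d|$ and $c\equiv d\pmod2$. Then there is a closed connected oriented smooth aspherical $4$-manifold with $\chi=c$ and $\sigma=d$.
\end{maintheorem}

It is asserted in \cite{Ca} that there are closed aspherical 4-manifolds with $\chi=\sigma=n$ for all $n\geq1$. That construction needs fillings with $\chi=0$ for the torus bundles with monodromy $B^{2k}$, and these are excluded by Theorem \ref{B} unless $3\mid k$. We discuss the discrepancy in \S\ref{s:other}, by an argument which does not use \cite{OA}.

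The closest precedent for Theorem \ref{A} is the theorem of Long and Reid \cite{LR} that the $\eta$-invariant of the geodesic boundary, or of the cusp section, of a hyperbolic 4-manifold is an integer. Their argument uses the hyperbolic metric of the filling, while ours uses no geometry in dimension four. The use of torus bundles over surfaces as connecting pieces is taken from \cite{Ed}. The use of ball quotients with $\chi=1$, and the idea of making new fillings by gluing products with semi-bundles, are taken from \cite{Ca}.

In \S\ref{s:notation} we fix notation and state the results on $L^2$-invariants that we shall quote. Theorem \ref{A} is proved in \S\ref{s:general}. We compute $\theta$ for Seifert manifolds with Euclidean base in \S\ref{s:seifert}, and construct fillings in \S\ref{s:existence}. Theorems \ref{B}, \ref{C} and \ref{D} are proved in \S\ref{s:class}. The last section treats some boundaries which are not amenable, and the relation with \cite{Ca}.

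\section{Notation and terminology}\label{s:notation}

All manifolds are compact and oriented unless we say otherwise, and $-N$ is $N$ with the opposite orientation. The letter $N$ always denotes a closed 3-manifold with aspherical components. We regard a closed connected aspherical 4-manifold as a filling of the empty set. By Whitehead's theorem on graphs of aspherical spaces, a connected manifold obtained by gluing fillings along boundary components is a filling, and the fundamental groups of the pieces inject.

We write $b_i$ for the rational Betti numbers and $\beta_i$ for the $L^2$-Betti numbers of the universal cover. Thus $\beta_i(W)$ is the dimension of $H_i(W;\mathcal N\pi)$, where $\mathcal N\pi$ is the von Neumann algebra of $\pi=\pi_1W$. A space is \emph{$L^2$-acyclic} if all $\beta_i$ vanish. We use the following standard properties \cite[Chapters 1 and 6]{Lu}. Dimension is additive on exact sequences, $\chi=\sum(-1)^i\beta_i$, and Poincar\'e-Lefschetz duality holds. If $Y\to W$ is $\pi_1$-injective then $H_i(Y;\mathcal N\pi)$ has dimension $\beta_i(Y)$. We also need three vanishing theorems.

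\begin{enumerate}
\item[(V1)] A closed orientable aspherical 3-manifold is $L^2$-acyclic (\cite{LL}, together with geometrization).
\item[(V2)] A finite aspherical complex whose fundamental group has an infinite amenable normal subgroup is $L^2$-acyclic \cite{CG2}.
\item[(V3)] If $X$ is a closed connected aspherical topological 4-manifold then $\beta_i(X)=0$ for $i\neq2$ \cite{OA}.
\end{enumerate}

A homomorphism $\pi_1W\to\Gamma$, for a topological 4-manifold $W$, determines a hermitian intersection form on $H_2(W;\mathcal N\Gamma)$, and hence an $L^2$-signature $\sigl(W,\Gamma)\in\R$. We write $\sigl(W)$ when $\Gamma=\pi_1W$. By definition,
\begin{equation}\label{e:bound}
|\sigl(W)|\leq\beta_2(W).
\end{equation}
If $\pi_1W\to\Gamma$ is injective on the fundamental group of each component of $N=\partial W$ then
\begin{equation}\label{e:rho}
\rho(N)=\sigma(W)-\sigl(W,\Gamma)
\end{equation}
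depends only on $N$. See \cite{CG1,CW}, and \cite[\S2]{Cha} for topological $W$; the opposite sign is also in common use. The invariant $\rho$ is additive under disjoint union, $\rho(\emptyset)=0$, and $\rho(-N)=-\rho(N)$. Since $\kappa$ is an integer, $\theta$ has the same three properties.

Analytically, $\rho(N)=\eta^{(2)}(N)-\eta(N)$ for any Riemannian metric, where $\eta$ is the Atiyah-Patodi-Singer invariant of the signature operator and $\eta^{(2)}$ is the integral over $N$ of a density defined by the universal cover \cite{CG1}. If the metric is flat or hyperbolic this density is zero, because every point of the universal cover is fixed by an orientation reversing isometry. In these cases
\begin{equation}\label{e:eta}
\rho(N)=-\eta(N).
\end{equation}

Let $T^2=\R^2/\Z^2$. For $\varphi\in\SL(2,\Z)$ let $T(\varphi)$ be the torus bundle with monodromy $\varphi$, so that $-T(\varphi)=T(\varphi^{-1})$. Let
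\[
K=T^2\times[-1,1]\big/(x,y,z)\sim(x+\tfrac12,-y,-z)
\]
be the orientable $I$-bundle over the Klein bottle, and identify $\partial K$ with $T^2\times\{1\}$. The \emph{semi-bundle} with gluing matrix $\varphi$ is $D(\varphi)=K\cup_\varphi(-K)$. Every oriented union of two copies of $K$ has this form, since $x\mapsto-x$ reverses the orientation of $K$. The double $D(I)$ is $T(-I)$. Finally, $S_e$ is the boundary of the disc bundle over $T^2$ with Euler number $e$. Thus $T(B)\cong\pm S_1$.

\section{General remarks on fillings}\label{s:general}

The boundary of a filling is invisible to $L^2$-homology, and so duality behaves as it does for closed manifolds.

\begin{lemma}\label{l:glue}
Let $W$ be a filling. Then $\chi(W)=\beta_2(W)-2\beta_1(W)$. If $W$ is obtained by gluing fillings $W_j$ along boundary components then
\[
\beta_i(W)=\sum_j\beta_i(W_j)\quad\text{and}\quad\sigl(W)=\sum_j\sigl(W_j).
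\]
\end{lemma}

\begin{proof}
Let $\pi=\pi_1W$. By (V1) and injectivity, $H_*(\partial W;\mathcal N\pi)$ has dimension 0. The exact sequence of the pair and duality give $\beta_i(W)=\beta_i(W,\partial W)=\beta_{4-i}(W)$. As $\pi$ is infinite $\beta_0(W)=0$, and the first formula follows. The second follows in the same way from the Mayer-Vietoris sequence. For the third, apply \eqref{e:rho} to $W$ and to each $W_j$. Ordinary signatures add, by Novikov additivity, and the terms $\rho(N')$ and $\rho(-N')$ cancel for each glued component $N'$.
\end{proof}

\begin{lemma}\label{l:parity}
If $W$ is a filling of $N$ then $\chi(W)+\sigma(W)\equiv\kappa(N)\pmod 2$, and hence
\begin{equation}\label{e:theta}
\theta(N)=\tfrac12\bigl(\chi(W)-\sigl(W)\bigr)\quad\text{in }\R/\Z.
\end{equation}
\end{lemma}

\begin{proof}
If $N$ is empty the congruence is immediate from Poincar\'e duality. Otherwise let $J$ be the image of $H_2(W;\Q)$ in $H_2(W,N;\Q)$. The intersection form induces a nonsingular form on $J$, so $\dim J\equiv\sigma(W)\pmod 2$. With rational coefficients there is an exact sequence
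\begin{multline*}
0\to J\to H_2(W,N)\to H_1(N)\to H_1(W)\\
\to H_1(W,N)\to H_0(N)\to H_0(W)\to0 .
\end{multline*}
The sum of the dimensions of its terms is even. By duality the two relative groups have dimensions $b_2(W)$ and $b_3(W)$, and this gives the congruence. Equation \eqref{e:theta} then follows from \eqref{e:rho}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If $N$ is nonempty, the double $X=W\cup_N(-W)$ is a closed aspherical 4-manifold, and $\beta_1(X)=2\beta_1(W)$ by Lemma \ref{l:glue}. Hence $\beta_1(W)=0$ in all cases, by (V3). Lemma \ref{l:glue}, \eqref{e:bound} and \eqref{e:rho} now give
\[
\chi(W)=\beta_2(W)\geq|\sigl(W)|=|\sigma(W)-\rho(N)|.
\]
The congruence is in Lemma \ref{l:parity}. If $\chi(W)\leq0$ then $\chi(W)=\sigl(W)=0$, and so $\theta(N)=0$ by \eqref{e:theta}.
\end{proof}

We shall call a smooth filling \emph{thin} if it is obtained by gluing, along boundary components, finitely many fillings each of whose fundamental groups has a nontrivial abelian normal subgroup. The next statement does not use (V3).

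\begin{corollary}\label{c:thin}
Thin fillings are $L^2$-acyclic. If $W$ is an $L^2$-acyclic filling then $\chi(W)=\sigl(W)=0$ and $\theta(\partial W)=0$.
\end{corollary}

\begin{proof}
The groups involved are torsion-free, so the abelian subgroups are infinite. The first assertion follows from (V2) and Lemma \ref{l:glue}, and the second from \eqref{e:bound} and \eqref{e:theta}.
\end{proof}

\section{Seifert manifolds with Euclidean base}\label{s:seifert}

The formula for $\rho$ in this section is the familiar adiabatic limit of the $\eta$-invariant. Since the relative signs of its terms matter here, we derive it from the $G$-signature theorem.

Let a finite cyclic group $G$ act smoothly and effectively on a closed 4-manifold $X$, preserving the orientation. Then $\sigma(X/G)-\sigma(X)/|G|$ is a sum of local terms \cite{HZ}. An isolated non-free orbit, with stabilizer $\Z/p$ acting on the tangent space $\mathbb C^2$ with weights $(1,q)$, contributes
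\[
-4s(q,p)=-\frac1p\sum_{j=1}^{p-1}\cot\frac{\pi j}{p}\cot\frac{\pi jq}{p}.
\]
If $|G|=2$, a fixed surface $F$ contributes $\frac12F\cdot F$.

\begin{lemma}\label{l:cover}
Let $G$ act as above on a $4$-manifold $\wh E$, freely on its boundary $\wh N$, which is connected and aspherical. Let $E=\wh E/G$ and $N=\wh N/G$, and let $\delta$ be the sum of the local terms of the action. Then
\[
\sigma(E)-\rho(N)=\frac{\sigma(\wh E)-\rho(\wh N)}{|G|}+\delta .
\]
\end{lemma}

\begin{proof}
Embed $\pi_1N$ in an acyclic group $A$ \cite{BDH}, and use the covering $\wh N\to N$ to obtain an embedding $\pi_1N\to\Gamma=A\times G$. The bordism group $\Omega_3(B\Gamma)\cong H_3(G;\Z)$ is finite, so some multiple $rN$ bounds a smooth manifold $V$ over $B\Gamma$. Let $\wh V$ be the induced $G$-cover. Restriction to a subgroup of finite index multiplies dimensions by the index, so $\sigl(\wh V,A)=|G|\,\sigl(V,\Gamma)$. Applying \eqref{e:rho} to $V$ and $\wh V$ gives
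\[
\sigma(V)-\sigma(\wh V)/|G|=r\bigl(\rho(N)-\rho(\wh N)/|G|\bigr).
\]
The $G$-signature theorem for the closed manifold $r\wh E\cup(-\wh V)$, with Novikov additivity, gives
\[
r\delta=r\bigl(\sigma(E)-\sigma(\wh E)/|G|\bigr)-\bigl(\sigma(V)-\sigma(\wh V)/|G|\bigr).
\]
The lemma follows from these two equations.
\end{proof}

A Seifert manifold with oriented base orbifold $\mathcal O$ and oriented fibres is the unit circle bundle of an orbifold complex line bundle $L$ over $\mathcal O$. We orient it as the boundary of the disc bundle. Its Euler number is $e=\deg L$. At the $i$th cone point the local group $\Z/p_i$ acts on base and fibre with weights $(1,q_i)$, where $q_i$ is prime to $p_i$. The bundle is determined by $e$ and the $q_i$, and $e\equiv\sum q_i/p_i\pmod\Z$.

\begin{lemma}\label{l:seifert}
Let $N$ be such a Seifert manifold, with $\mathcal O$ Euclidean. Then
\[
\rho(N)=\sgn(e)-\frac e3+4\sum s(q_i,p_i)
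\quad\text{and}\quad
\theta(N)=-\frac e6+2\sum s(q_i,p_i).
\]
Moreover $6\theta(N)=e$ in $\R/\Z$. In particular, $\theta(S_e)=-e/6$.
\end{lemma}

\begin{proof}
Let $E$ be the space underlying the disc bundle. Then $\sigma(E)=\sgn(e)$. Put $f(e)=\sgn(e)-\rho(S_e)$, an odd function of $e\in\Z$. A cyclic cover of $T^2$ of degree $d$ induces a free covering of the disc bundle with Euler number 1 by that with Euler number $d$. Lemma \ref{l:cover} gives $f(d)=df(1)$. The fibrewise involution $-1$ on the disc bundle with Euler number 1 fixes the zero section, and its quotient is the disc bundle with Euler number 2. Hence $f(2)=\frac12f(1)+\frac12$. Therefore $f(1)=\frac13$, and $f(e)=e/3$ for all $e$.

In general $\mathcal O=T^2/G$ with $G$ cyclic. The pullback $\wh E$ of $E$ is a disc bundle over $T^2$ with Euler number $|G|e$. The group $G$ acts freely on $\partial\wh E$, and has one isolated non-free orbit for each cone point. By Lemma \ref{l:cover},
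\[
\sgn(e)-\rho(N)=e/3-4\sum s(q_i,p_i).
\]
If $\mathcal O$ has genus $g$ then $b_1(N)$ is $2g$ when $e\neq0$ and $2g+1$ when $e=0$. In both cases $\sgn(e)+\kappa(N)$ is even, and we obtain the formula for $\theta$.

Finally each $p_i$ is 2, 3, 4 or 6, so we may take $q_i=\pm1$. Then
\[
12s(q_i,p_i)=q_i(p_i-1)(p_i-2)/p_i\equiv2q_i/p_i\pmod\Z ,
\]
and so $6\theta(N)\equiv-e+2\sum q_i/p_i\equiv e$.
\end{proof}

\section{Existence: realization of fillings}\label{s:existence}

We shall use four kinds of pieces.

\smallskip
\noindent\emph{Torus bundles.} A $T^2$-bundle with structure group $\SL(2,\Z)$ over a compact connected surface with nonempty boundary, other than the disc, is a thin filling. Taking the base to be planar, we obtain thin fillings of
\begin{equation}\label{e:planar}
T(\varphi_1)\sqcup\dots\sqcup T(\varphi_r)\sqcup-T(\varphi_1\cdots\varphi_r)
\end{equation}
for all $r\geq1$ and $\varphi_j\in\SL(2,\Z)$. Taking a base of positive genus with one boundary circle, we obtain a thin filling of $T(\psi)$ whenever $\ab(\psi)=0$.

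\smallskip
\noindent\emph{Twisted $I$-bundles.} Let $j$ be a free orientation reversing involution of a connected $N$. The mapping cylinder of $N\to N/j$ is a filling of $N$. (Compare case (3b) of \cite[Theorem A]{DH}.) It is thin if $\pi_1N$ has a nontrivial characteristic abelian subgroup. This applies to $T(-I)$, which is the quotient of $\R^3$ by the group generated by $\Z^3$ and $(x,y,z)\mapsto(-x,-y,z+\frac12)$. The map $(x,y,z)\mapsto(x+\frac12,-y,z)$ normalizes this group and has its square in it. Each element of the resulting nontrivial coset translates either $x$ or $z$ by an odd multiple of $\frac12$, so the induced involution is free.

\begin{lemma}\label{l:torus}
There is a sign $\epsilon$ such that $\theta(T(\varphi))=\epsilon\ab(\varphi)/6$ for all $\varphi\in\SL(2,\Z)$. If $\theta(T(\varphi))=0$ then $T(\varphi)$ has a thin filling.
\end{lemma}

\begin{proof}
By \eqref{e:planar} and Corollary \ref{c:thin}, $\varphi\mapsto\theta(T(\varphi))$ is a homomorphism to $\R/\Z$. It factors through $\ab$, and its value on $B$ is $\theta(\pm S_1)=\mp\frac16$, by Lemma \ref{l:seifert}. If it vanishes on $\varphi$ then $\ab(\varphi)$ is 0 or 6. The first case was treated above. In the second $\varphi=(-I)\psi$ with $\ab(\psi)=0$, because $\ab(-I)=6$. We then glue thin fillings of $T(-I)$ and $T(\psi)$ to one of $T(\varphi)\sqcup-T(-I)\sqcup-T(\psi)$.
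\end{proof}

The remaining two kinds of pieces reduce other boundaries to torus bundles.

\begin{lemma}\label{l:semi}
For each $\varphi\in\SL(2,\Z)$ there is a thin filling of
\[
D(\varphi)\sqcup T(-I)\sqcup T(\varphi^{\pm1}),
\]
for some choice of the sign. Hence $\theta(D(\varphi))=\pm\ab(\varphi)/6$.
\end{lemma}

\begin{proof}
Start with $D(I)\times[0,1]$ and $T(\psi)\times[0,1]$. Identify a bicollar of the middle torus in $D(I)\times\{1\}$ with a bicollar of a fibre in $T(\psi)\times\{1\}$, by the identity on $T^2$, choosing the direction of the collar so that the union $V$ is oriented. Then $V$ is aspherical and
\[
\pi_1V=\pi_1D(I)*_{\Z^2}\pi_1T(\psi).
\]
Two components of $\partial V$ are copies of $D(I)=T(-I)$ and $T(\psi)$, and they are $\pi_1$-injective. The third consists of two copies of $K$ joined by $T(\psi)$ cut open along a fibre. It is therefore $\pm D(\psi^{\pm1})$, and we choose $\psi=\varphi^{\pm1}$ and the orientation of $V$ so that it is $D(\varphi)$.

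The subgroup $\Z^2$ is normal in both factors, and hence in $\pi_1V$. The quotient is $\langle a\rangle*\langle b\rangle*\langle t\rangle$, where $a$ and $b$ have order 2 and $t$ has infinite order. The group $\pi_1D(\varphi)$ is an extension of $\Z/2*\Z/2$ by the same $\Z^2$, and the two generators of $\Z/2*\Z/2$ map to $a$ and $t^{\pm1}bt^{\mp1}$. These generate an infinite dihedral group, so $\pi_1D(\varphi)$ injects. Thus $V$ is a thin filling. The last assertion follows from Corollary \ref{c:thin} and Lemma \ref{l:torus}.
\end{proof}

\begin{lemma}\label{l:euler}
Let $N$ and $N'$ be aspherical Seifert manifolds with oriented fibres over the same oriented orbifold $\mathcal O$, with the same local invariants. Let $n\in\Z$ be the difference of their Euler numbers. Then there is a thin filling of $N\sqcup-N'\sqcup S_{\pm n}$, for some choice of the sign.
\end{lemma}

\begin{proof}
Choose an embedded circle $\gamma$ in the interior of $\mathcal O\times[0,1]$ which avoids the singular set and has infinite order in the orbifold fundamental group. Let $Q$ be the complement of an open tubular neighbourhood of $\gamma$. Let $\alpha$ be an arc in the nonsingular part of $Q$ from the new boundary torus to $\mathcal O\times\{1\}$, and let $L_\alpha$ be the line bundle on $Q$ whose Euler class is dual to $\alpha$. Pull the line bundle of $N$ back to $Q$, tensor it with $L_\alpha^{\pm n}$, and let $V$ be the unit circle bundle. The local groups act freely on the circles, so $V$ is a manifold. For the appropriate sign its boundary is as stated.

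The orbifold $\mathcal O$ is finitely covered by a closed aspherical surface $F$. The induced cover $\wh Q$ of $Q$ is the exterior of a link in $F\times[0,1]$, all of whose components are homotopically nontrivial. A 2-sphere in $\wh Q$ bounds a ball in $F\times[0,1]$, and this ball contains no component of the link. Hence $\wh Q$ is irreducible, and so it is aspherical. The two copies of $F$ are $\pi_1$-injective. So are the boundary tori, by the loop theorem, since $\wh Q$ is irreducible and is not a solid torus.

Thus $V$ is finitely covered by a circle bundle over $\wh Q$, which is aspherical and has $\pi_1$-injective boundary. It follows that $V$ is aspherical and that the boundary groups, being torsion-free, inject into $\pi_1V$. The regular fibre generates an infinite cyclic central subgroup.
\end{proof}

Suppose that $N$ is connected and that $\pi_1N$ is elementary amenable. By geometrization $N$ is a flat, Nil or Sol manifold. It is then a torus bundle, a semi-bundle, or a Seifert manifold over one of the three Euclidean orbifolds in Theorem \ref{B}(2). (See \cite{AFW,Sc}.)

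\begin{proposition}\label{p:fill}
Let $N$ be nonempty. Suppose that each component $N_j$ has elementary amenable fundamental group and satisfies $6\theta(N_j)=0$. If $\theta(N)=0$ then $N$ has a thin filling.
\end{proposition}

\begin{proof}
We first find for each $j$ a thin filling $V_j$ of $N_j\sqcup-U_j$, where $U_j$ is a nonempty union of torus bundles. If $N_j$ is a torus bundle take $N_j\times[0,1]$, and if it is a semi-bundle use Lemma \ref{l:semi}. In the remaining case the Euler number of $N_j$ is an integer, by Lemma \ref{l:seifert}. Lemma \ref{l:euler} then applies, with $N'$ the Seifert manifold with the same local invariants and Euler number 0. This $N'$ fibres over the circle, with fibre an orientable surface covering the Euclidean base, so it is a torus bundle. So is $S_{\pm n}$.

Let $U=\bigsqcup U_j$. By \eqref{e:planar} there is a thin filling $V'$ of $U\sqcup-T(\psi)$, for some $\psi$. Corollary \ref{c:thin} gives $\theta(T(\psi))=\theta(U)=\theta(N)=0$. Hence $T(\psi)$ has a thin filling $V''$, by Lemma \ref{l:torus}. The union of the $V_j$, $V'$ and $V''$ is connected, and is a thin filling of $N$.
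\end{proof}

\section{Classification}\label{s:class}

\begin{proof}[Proof of Theorem \ref{B}]
The condition $\theta(N)=0$ is necessary by Theorem \ref{A}. It is sufficient by Proposition \ref{p:fill} and Corollary \ref{c:thin}. The explicit forms of the condition are given by Lemmas \ref{l:torus} and \ref{l:semi} in case (1), and by Lemma \ref{l:seifert} in case (2).
\end{proof}

Five of the orientable flat 3-manifolds are torus bundles, with monodromy of order 1, 2, 3, 4 and 6. The corresponding values of $\ab$ are $0$, $6$, $\pm4$, $\pm3$ and $\pm2$. The sixth is the Hantzsche-Wendt manifold. Thus only $T^3$ and $T(-I)$ have fillings with $\chi=0$.

For the remaining theorems we need two smooth fillings with $\chi=1$.

The first is due to Hirzebruch \cite{Hi}; see also \cite{DS}. There is an abelian surface whose blow-up at one point contains four disjoint elliptic curves of self-intersection $-1$, with complement a complex hyperbolic manifold of finite volume. Let $P$ be the exterior of these curves. It is a filling of four copies of $S_1$. The blow-up has $\chi=1$ and $\sigma=-1$, so $\chi(P)=1$ and $\sigma(P)=3$. Since $\rho(S_1)=\frac23$,
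\[
\sigl(P)=\tfrac13\quad\text{and}\quad\theta(\partial P)=\tfrac13 .
\]

The second is the compact core $H$ of an orientable cusped hyperbolic 4-manifold of finite volume with $\chi=1$. Such manifolds were found by Ratcliffe and Tschantz \cite{RT}. The boundary of $H$ is flat, and $\sigma(H)=-\eta(\partial H)$ by \cite{LR}. From \eqref{e:rho}, \eqref{e:eta} and \eqref{e:theta} we obtain
\[
\sigl(H)=0\quad\text{and}\quad\theta(\partial H)=\tfrac12 .
\]

Every component of $\partial P$ and of $\partial H$ is a torus bundle or a semi-bundle, and so has $6\theta=0$.

\begin{proof}[Proof of Theorem \ref{C}]
Case (0) and the lower bounds follow from Theorems \ref{A} and \ref{B}. For $\theta(N)=\frac12$, $\pm\frac13$ or $\pm\frac16$ let $Z$ be $H$, $\pm P$ or $H\sqcup\mp P$, respectively. Then $\theta(N\sqcup-\partial Z)=0$, so $N\sqcup-\partial Z$ has a thin filling $V$, by Proposition \ref{p:fill}. The union $V\cup Z$ is a filling of $N$ with Euler characteristic $\chi(Z)$, which is 1, 1 or 2, respectively.

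Suppose that $\theta(N)=\pm\frac16$ and that $W$ is a filling of $N$ with $\chi(W)=1$. Then $|\sigl(W)|\leq1$ by Theorem \ref{A}, and so $\sigl(W)=\pm\frac23$ by \eqref{e:theta}. The disjoint union of six copies of $-N$ has $\theta=0$, and hence has a thin filling. Gluing six copies of $W$ to it gives a closed aspherical manifold $X$ with $\chi(X)=6$. By Lemma \ref{l:glue}, $\sigma(X)=\sigl(X)=\pm4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
We may assume that $d\geq0$. If $c=0$ take $T^4$. Otherwise let $Z$ be the disjoint union of $3d$ copies of $P$ and $c-3d$ copies of $H$. The second number is even, so $\theta(\partial Z)=0$. Let $V$ be a thin filling of $-\partial Z$, and let $X=V\cup Z$. Then $X$ is closed, connected, smooth and aspherical. It has $\chi(X)=c$, and $\sigma(X)=\sigl(X)=3d\cdot\frac13=d$ by Lemma \ref{l:glue} and Corollary \ref{c:thin}.
\end{proof}

\section{Other boundaries}\label{s:other}

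Theorem \ref{A} places no restriction on $\pi_1N$, and it also applies to the nonamenable geometries.

\begin{corollary}
An oriented circle bundle over a closed oriented surface of genus $g\geq1$ has a filling with $\chi=0$ if and only if its Euler number is divisible by $6$.
\end{corollary}

\begin{proof}
Let $N$ be the bundle, $F$ its base and $e$ its Euler number. The product of a reflection of $F$ with the half turn of $S^1$ is a free orientation reversing involution, so $F\times S^1$ has a thin filling. Together with Lemma \ref{l:euler} this gives a thin filling of $N\sqcup S_{\pm e}$. Hence $\theta(N)=\pm e/6$, and the condition is necessary by Theorem \ref{A}. If $6\mid e$ then $S_{\mp e}$ has a thin filling, by Proposition \ref{p:fill}, and so $N$ has one.
\end{proof}

\begin{corollary}
A closed hyperbolic $3$-manifold whose $\eta$-invariant is not an integer has no filling with $\chi=0$. There are infinitely many such manifolds.
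\end{corollary}

\begin{proof}
The first assertion follows from Theorem \ref{A} and \eqref{e:eta}. The $\eta$-invariants of closed hyperbolic 3-manifolds are dense in $\R$ \cite{MN}.
\end{proof}

We do not know whether $\theta$ is the only obstruction for general $N$, or whether the least Euler characteristic of a filling is bounded.

L\"oh, Moraschini and Raptis asked whether every $N$ with amenable fundamental group has a filling with zero simplicial volume, and whether every such filling has $\chi=0$ \cite[Questions 3.28 and 2.13]{LMR}. The second question is a relative form of a well-known question of Gromov. By Theorem \ref{A}, applied to the Hantzsche-Wendt manifold, at least one of the two has a negative answer.

We conclude with the construction in \cite[\S3]{Ca}. A filling of $T(B^{2k})$ is proposed there for each $k\geq1$. It is obtained from two copies of $D(\varphi)\times[0,1]$, with $\varphi=B^k$, by gluing along two copies of $K$ and then identifying two boundary components. The pieces and the submanifolds along which they meet are aspherical and $\pi_1$-injective, with infinite solvable fundamental groups. By (V2) and the Mayer-Vietoris sequence the result is $L^2$-acyclic. But $\theta(T(B^{2k}))=\pm k/3$, so Corollary \ref{c:thin} shows that its oriented boundary cannot be $T(B^{2k})$ unless $3\mid k$.

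The slip appears to be in the monodromy. With $\tau=\left(\begin{smallmatrix}-1&0\\0&1\end{smallmatrix}\right)$, the gluings prescribed in \cite{Ca} give $(\tau\varphi)^2$ rather than $\varphi\tau\varphi^{-1}\tau$, and $(\tau B^k)^2=I$. More generally, the ball quotients used there have $\sigl=\pm\chi/3$. By Lemma \ref{l:glue}, every closed manifold glued from them and from $L^2$-acyclic fillings satisfies $\chi\geq3|\sigma|$. The virtual filling theorem of \cite{Ca} is consistent with our results. However Edmonds' conjecture that some closed oriented aspherical 4-manifold has $\chi=1$, and his conjectured inequality $\chi\geq3|\sigma|$, are not settled by that paper. According to \cite{Ca} there were no earlier orientable examples with $\chi=5$, 7 or 11; these are supplied by Theorem \ref{D}.

\end{document}
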